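\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\kk}{\mathrm k}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Log}{\mathrm{Log}}
\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
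\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}\newcommand{\fq}{\mathfrak q}
\newcommand{\w}{\mathsf w}\newcommand{\m}{\mathsf m}\newcommand{\uu}{\mathbf u}
\newcommand{\cc}{\mathbf c}\newcommand{\yy}{\mathbf y}\newcommand{\ii}{\boldsymbol i}

\begin{document}
\title[Standard $L$-functions of $\GL_N$]{Archimedean Non-vanishing, Period Relations, and $p$-adic Standard $L$-functions of $\GL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_N$ over a totally real field. We make no assumption on the rank or the weight, and we do not assume that $\Pi$ is self-dual. We
(1) extend the Friedberg--Jacquet integral to representations without a Shalika model and prove its non-vanishing on cohomological vectors;
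(2) prove the algebraicity and the period relations predicted by Deligne and Blasius for the critical values of the finite order twists of $L(s,\Pi)$, central values included;
(3) construct, for nearly ordinary $\Pi$, the $p$-adic $L$-function conjectured by Coates, Perrin-Riou and Panchishkin.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Pi$ be a cuspidal automorphic representation of $\GL_{2n}$ with a Shalika model. S. Friedberg and H. Jacquet \cite{FJ} wrote $L(s,\Pi\otimes\chi)$ as the integral of a cusp form over $\GL_n\times\GL_n$. For cohomological $\Pi$ this integral is a modular symbol. It has been used to prove the algebraicity of critical values \cite{GR,JST,JLST} and to construct $p$-adic $L$-functions \cite{AG,Ge,DJR}. The archimedean non-vanishing needed for this was proved in \cite{Su19,CJLT} at real places, and by B. Lin and F. Tian \cite{LT} at complex places.

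A Shalika model forces $\Pi$ to be essentially self-dual of even rank. The conjectures behind these works have no such hypothesis. For an arbitrary regular algebraic cuspidal representation $\Pi$ of $\GL_N$, they pose two \textbf{problems}.
\begin{itemize}
\item Show that the critical values of all finite order twists of $L(s,\Pi)$ are governed by one period for each sign \cite{De,Bl}.
\item Interpolate these values by a $p$-adic measure when $\Pi$ is nearly ordinary \cite{CPR,Pa}.
\end{itemize}

Both are classical for $N\le2$. D. Loeffler and C. Williams \cite{LW} solved them for $\GL_3$ over $\Q$, and formulated the precise conjectures for all odd $N$. For general $\Pi$ with $N\ge4$ there are algebraicity results of Mahnkopf \cite{Mah}, Harder--Raghuram \cite{HR}, S.-Y. Chen \cite{Ch} and Rai--Sachdeva \cite{RS}. These concern particular ratios, or need conditions on the weight. The usual induction through $\GL_N\times\GL_{N-1}$ introduces auxiliary $L$-values. For small weights, for instance for constant coefficients, these values are central, and they are not known to be non-zero.

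In this paper we solve both problems over totally real fields, for every $N$ and every weight. There are three main points.
\begin{enumerate}
\item We integrate a cusp form over only \textbf{one} of the two diagonal blocks. The result is $L(s,\Pi\otimes\chi)$ times a cohomology class on the other block, and this class depends on $\chi$ only through its sign.
\item The class can be tested against the integral of Bump and Friedberg \cite{BF}. The auxiliary $L$-value is then an exterior square at the \textbf{edge} of the critical strip, which never vanishes.
\item The archimedean non-vanishing is reduced to a positivity theorem of B. Sun. The archimedean period relations come from an explicit homotopy.
\end{enumerate}
The local theory of Bump--Friedberg integrals is developed in the recent preprint \cite{LBF}, which announces future applications to special values of standard $L$-functions. We do not use its results.

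\subsection{Cohomological representations of $\GL_N$}
Let $\kk$ be a totally real field of degree $r$, with adele ring $\A$. Let $\ii=\sqrt{-1}$, and let $\psi$ be the character of $\kk\backslash\A$ which is $e^{2\pi\ii x}$ at each real place. Fix $N\ge3$ and put
$$a=\lceil N/2\rceil,\qquad n=\lfloor N/2\rfloor,\qquad b=an,\qquad \kappa=\tfrac12(a-n+1).$$
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_N(\A)$. Thus $\Pi_\infty\otimes F_\nu^\vee$ has non-zero relative Lie algebra cohomology, where $F_\nu$ is the algebraic representation of some highest weight $\nu=(\nu_{v,1}\ge\dots\ge\nu_{v,N})_{v\mid\infty}$. By \cite{Cl}, the sum $\w=\nu_{v,i}+\nu_{v,N+1-i}$ is independent of $v$ and $i$, and $\Pi^u=\Pi\otimes|\det|^{-\w/2}$ is unitary and tempered at infinity. Moreover, for $\sigma\in\mathrm{Aut}(\C)$ there is a conjugate ${}^\sigma\Pi$ of the same kind, whose weight is obtained by permuting the places. If $N$ is odd then $\w$ is even, and we twist so that $\w=0$.

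Let $\chi$ be a Hecke character of finite order and let $j\in\Z$. The \emph{sign} of $(\chi,j)$ is $\varepsilon=\chi_\infty\sgn^j$. We call $(\chi,j)$ \emph{critical} if
\begin{equation}\label{crit}
-\nu_{v,a}\le j\le-\nu_{v,a+1}\quad\text{for all }v\mid\infty
\end{equation}
and, when $N$ is odd, $\varepsilon=\omega_{\Pi_\infty}\sgn^a$. Here $\omega_\Pi$ is the central character. For even $N$ the numbers $L(\kappa+j,\Pi\otimes\chi)$ are all the critical values. For odd $N$ they are those to the right of the centre, and the functional equation reduces the others to the same values for $\Pi^\vee$. Global $L$-functions are taken without archimedean factors. Put
$$e_\infty(j)=\ii^{\,arj}\prod_{v\mid\infty}\prod_{i=1}^a\Gamma_\C(\nu_{v,i}+j+a+1-i),\qquad \Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s).$$
Let $t_\sigma\in\widehat\Z^\times$ be the cyclotomic character of $\sigma$. The Gauss sum $\mathcal G(\chi)$ is normalized so that $\sigma(\mathcal G(\chi))={}^\sigma\chi(t_\sigma)\,\mathcal G({}^\sigma\chi)$.

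\subsection{Nearly ordinary representations}
Fix a prime $p$ and an isomorphism $\C\simeq\overline\Q_p$. Let $\overline Q$ be the lower block triangular subgroup of type $(a,n)$. We call $\Pi$ \emph{nearly ordinary} at $p$ if each $\Pi_v$ with $v\mid p$ is a quotient of a normalized induction $\Ind_{\overline Q}(\pi_{1,v}\otimes\pi_{2,v})$, with $\pi_{i,v}$ irreducible, in such a way that
\begin{equation}\label{ord}
\alpha\cdot p^{\sum_{v\mid\infty}\sum_{i\le a}\nu_{v,i}}\ \text{ is a $p$-adic unit},\qquad\text{where }\ \alpha=p^{rb/2}\prod_{v\mid p}\omega_{\pi_{1,v}}(p).
\end{equation}
This is the Panchishkin condition. It involves a single maximal parabolic subgroup and allows any ramification. Let $L^{(p)}$ denote the $L$-function without its factors above $p$, and put
$$L^{[p]}(s,\Pi\otimes\chi)=L^{(p)}(s,\Pi\otimes\chi)\prod_{v\mid p}\gamma(1-s,\pi_{1,v}^\vee\otimes\chi_v^{-1},\psi_v).$$
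Let $\mathrm{Cl}_\beta$ be the narrow ray class group of $\kk$ modulo $p^\beta$, and $\mathrm{Cl}_\infty=\varprojlim\mathrm{Cl}_\beta$. The cyclotomic character of $\mathrm{Cl}_\infty$ is $\cN(x)=\mathbf n(x)\mathrm N(x_p)$, where $\mathrm N$ is the norm to $\Q$ and $\mathbf n(x)=|x_f|\,\sgn\,\mathrm N(x_\infty)$.

\subsection{Period relations and $p$-adic interpolation}

\begin{thm}[Period relations]\label{thmA}
There are non-zero complex numbers $\Omega^\varepsilon({}^\sigma\Pi)$ such that, for every critical pair $(\chi,j)$ of sign $\varepsilon$ and every $\sigma\in\mathrm{Aut}(\C)$,
$$\sigma\left(\frac{e_\infty(j)\,L(\kappa+j,\Pi\otimes\chi)}{\mathcal G(\chi)^a\,\Omega^\varepsilon(\Pi)}\right)=\frac{e_\infty(j)\,L(\kappa+j,{}^\sigma\Pi\otimes{}^\sigma\chi)}{\mathcal G({}^\sigma\chi)^a\,\Omega^\varepsilon({}^\sigma\Pi)}.$$
In particular the quotient lies in the number field $\Q(\Pi,\chi)$.
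\end{thm}

\begin{cor}
For every critical pair, $L(\kappa+j,\Pi\otimes\chi)=0$ if and only if $L(\kappa+j,{}^\sigma\Pi\otimes{}^\sigma\chi)=0$.
\end{cor}

The corollary is of interest at the centre. For self-dual representations compare \cite{GR,CK}.

\begin{thm}[$p$-adic $L$-functions]\label{thmB}
Suppose that $\Pi$ is nearly ordinary at $p$. There is a bounded measure $\mu$ on $\mathrm{Cl}_\infty$, with values in a finite extension of $\Q_p$, such that
$$\int_{\mathrm{Cl}_\infty}\chi\,\cN^j\,d\mu=\frac{e_\infty(j)\,L^{[p]}(\kappa+j,\Pi\otimes\chi)}{\Omega^\varepsilon(\Pi)}$$
for every critical pair $(\chi,j)$ with $\chi$ unramified outside $p\infty$, where $\varepsilon$ is the sign of the pair.
\end{thm}

The periods are automorphic, and we do not compare them with motivic periods. We also do not treat complex places, where the auxiliary exterior square value can become central.

\section{Friedberg--Jacquet Integrals without Shalika Models}

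Let $G=\GL_N$ and $H=\GL_a\times\GL_n$. Let $Q=HU_0$ be the upper parabolic subgroup, with $U_0=\Mat_{a\times n}$. To treat both parities together, let $V$ be the space of columns of length $a$ if $N$ is odd, and $V=0$ if $N$ is even. Then $U=U_0\oplus V$ is $\Mat_a$, and we write its elements as $\uu(X)$.

Embed $\GL_n$ in the upper left corner of $\GL_a$. Form $\widetilde Q=H\ltimes U$, where $(h_1,h_2)$ acts by $X\mapsto h_1Xh_2^{-1}$. We write $g$ for $(g,1)\in H$ and $\Delta h$ for $(h,h)$. Let $P_a\subset\GL_a$ be the subgroup with last row $e_a=(0,\dots,0,1)$, and put
$$R=P_a\cap\GL_n.$$
So $R$ is the mirabolic subgroup of $\GL_n$ if $N$ is even, and $R=\GL_n$ if $N$ is odd.

The group $\widetilde Q$ maps onto $Q$ and onto $\GL_a\ltimes V$. The latter acts on the Schwartz space $\cS(V)$ by $(g\Phi)(x)=\Phi(g^{-1}x)$ and $(\mathsf v\Phi)(x)=\Phi(x+\mathsf v)$. For a representation $\pi$ of $G$ we obtain a representation
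$$\cR=\pi\otimes\cS(V)$$
of $\widetilde Q$. For a row vector $y$ put $\widehat\Phi(y)=\int\Phi(x)\psi(-yx)\,dx$. When $N$ is even, $\cR=\pi$ and all factors involving $\Phi$ are to be omitted.

\subsection{Local integrals}
Let $\pi=\Pi_v$. Let $J$ be the space of coinvariants of $\pi$ for the character $\psi(\tr X)$ of $U_0$. At a real place we take the Hausdorff quotient. The map $[u\otimes\Phi]=\widehat\Phi(e_a)[u]$ from $\cR$ to $J$ satisfies
\begin{equation}\label{equiv}
[g\,\uu(X)x]=\psi(\tr gX)\,[gx]\qquad(g\in\GL_a,\ X\in\Mat_a).
\end{equation}
Let $\GL_n$ act on $J$ by $h[x]=|\det h|^{-\w}[\Delta h\,x]$. Define the $J$-valued integral
$$Z(z,\chi,x)=\int_{\GL_a(\kk_v)}[gx]\,\chi(\det g)|\det g|^z\,dg .$$
At a finite place, Haar measures take rational values, and $Z$ is a Laurent series in $q_v^{-z}$. As in \cite{FJ,AGJ}, we compare $Z$ with the Godement--Jacquet integral. The idea of using a model which is not unique goes back to \cite{PSR}.

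\begin{prop}\label{local}
\begin{enumerate}
\item If $v$ is finite, $Z$ maps $\cR$ onto $L(z+\kappa,\pi\otimes\chi)\,J[q_v^{\pm z}]$. For unramified data, $Z(z,\chi,x)=L(z+\kappa,\pi\otimes\chi)[x]$.
\item If $v$ is real, $Z$ converges for large $\mathrm{Re}\,z$ and is $L(z+\kappa,\pi\otimes\chi)$ times an entire function. Away from the poles it is continuous in $u$ and $\Phi$, and has dense image in $J$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $s=z+\kappa$. For $\Psi\in\cS(\Mat_N)$ and $\phi\in\cS(\Mat_a)$ let
$$\pi(\Psi,s)u=\int_G\Psi(g)\chi(\det g)|\det g|^{s+\frac{N-1}2}gu\,dg,\qquad I(\phi,u)=\int_{\GL_a}\phi(g)[gu]\chi(\det g)|\det g|^{z+a-n}dg.$$
By \cite{GJ,Ja79}, $\pi(\Psi,s)u/L(s,\pi\otimes\chi)$ is entire, and is a Laurent polynomial if $v$ is finite. At a real place this holds for the smooth vector itself, continuously in $\Psi$ and $u$. Indeed, an embedding into a principal series gives the continuation through Tate integrals, and the poles can be tested on the dense set of polynomials times the Gaussian.

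By the Dixmier--Malliavin theorem, every $u$ is a finite sum of convolutions with test functions on $U_0$. So \eqref{equiv} shows that every $Z(z,\chi,x)$ is a finite sum of integrals $I(\phi,u)$. Conversely, $I(\phi,u)$ has the form $Z(z,\chi,x)$ when $\phi$ is a function of the first $n$ rows times a function of the remaining row. Letting $\phi$ concentrate at $1$ gives the density in (2).

Almost every element of $G$ is uniquely $\uu(X)g\rho$, where $X\in U_0$, $g\in\GL_a$, and $\rho$ lies in the subgroup whose first $a$ rows are those of the identity. Take
$$\Psi_s=\phi(g)\,\phi'(X)\,f(\rho)\,\chi(\det\rho)^{-1}|\det\rho|^{-s-\frac{N-1}2},\qquad\int\phi'(X)\psi(\tr X)\,dX=1,$$
with $f$ a test function. Then $\Psi_s\in\cS(\Mat_N)$ and $[\pi(\Psi_s,s)u]=I(\phi,\pi(f)u)$. The vectors $\pi(f)u$ span $\pi$. This proves (2) and one inclusion in (1).

Now let $v$ be finite, and compute $[\pi(\Psi,s)u]$ in Iwasawa coordinates $\uu(X)(g,h)k$. The support of $\Psi$ bounds $h$, and the integration against $\psi(\tr X)$ bounds $h^{-1}$. So $[\pi(\Psi,s)u]$ is a $\C[q_v^{\pm z}]$-combination of integrals $I(\phi,u')$. It lies in the image of $Z$, which is a $\C[q_v^{\pm z}]$-module. For unramified data and $\Psi=1_{\Mat_N(\cO_v)}$, only $h\in\GL_n(\cO_v)$ contributes, and we obtain the unramified formula.

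Finally, $L(s,\pi\otimes\chi)=\sum_i\langle\pi(\Psi_i,s)u_i,u_i^\vee\rangle$ for suitable data. Given $u$, choose test functions $f_i$ on $G$ with $\pi(f_i)=u\otimes u_i^\vee$. Then $L(s,\pi\otimes\chi)u=\sum_i\pi(f_i)\pi(\Psi_i,s)u_i$, and this is a $\C[q_v^{\pm z}]$-combination of vectors $\pi(\Psi,s)u_i$. Hence $Z$ is onto.
\end{proof}

\subsection{Global integrals}
Write $[M]=M(\kk)\backslash M(\A)$. For $x=\varphi\otimes\Phi$ in $\Pi\otimes\cS(V(\A))$ and $q\in\widetilde Q(\A)$, put $\varphi_x(q)=\varphi(q)\sum_{\mathsf v\in V(\kk)}(q\Phi)(\mathsf v)$. For $h\in[\GL_n]$ define
\begin{align*}
S(x)(h)&=|\det h|^{-\w}\int_{[U]}\varphi_x(\uu(X)\Delta h)\,\psi(-\tr X)\,dX,\\
\Theta(z,\chi,x)(h)&=|\det h|^{-\w}\int_{[\GL_a]}\varphi_x(g\,\Delta h)\,\chi(\det g)|\det g|^z\,dg.
\end{align*}
We use rapid decay in the following form. For $\varphi\in\Pi^u$, an upper unipotent $u$, a diagonal $t$, and $k$ in a compact set,
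\begin{equation}\label{decay}
\varphi(utk)\ll_M\delta(t)^{-M}\qquad(M\ge0),
\end{equation}
where $\delta$ is the modular character of any standard maximal parabolic subgroup. It follows that $\Theta$ is entire in $z$. It also follows that $S$ maps continuously to the space $\cS_n$ of Schwartz functions on $[\GL_n]/\R_+$ (for $N$ even) or on $[\GL_n]$ (for $N$ odd). The map $S$ factors through $J_v$ at every place.

\begin{prop}\label{global}
Let $x=\otimes x_v$. Suppose that $Z(z,\chi_v,x_v)=A_v(z)\zeta_v$ at every finite place, with $\zeta_v\in J_v$ and $\zeta_v=[x_v]$ almost everywhere. Put $A=\prod_vA_v$ and $\zeta=\otimes\zeta_v$. Then, as meromorphic functions,
$$\Theta(z,\chi,x)=A(z)\;S\Big(\bigotimes_{v\mid\infty}Z(z,\chi_v,x_v)\otimes\zeta\Big).$$
\end{prop}

\begin{proof}
We follow the unfolding of \cite{FJ}, which turns out to use only the first block. It suffices to treat $h=1$ and large $\mathrm{Re}\,z$. Expand $\varphi_x=\sum_B\varphi_{x,B}$ along $[U]$, with characters $\psi(\tr BX)$ for $B\in\Mat_a(\kk)$.

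Write $\varphi$ as a sum of convolutions on $U_0(\A)$. This bounds $\sum_B|\varphi_{x,B}(g)|$ by a function of moderate growth times finitely many terms $\sup_{u\in U_0(\A)}|\varphi'(ug)|$. Let $g=tg^1$, with $t\in\R_+$ and $g^1$ in a Siegel set with $|\det g^1|=1$. By \eqref{decay}, these terms are $O\big((t\|g^1\|^{c})^{-M}\big)$ for a fixed $c>0$ and all $M\ge 0$, up to a fixed power of $t$. So we may integrate term by term.

Let $B$ be singular, with kernel $W$. Its stabilizer in $\GL_a$ has the normal subgroup $\Hom(\kk^a/W,W)$, which leaves invariant the factor of $\varphi_{x,B}$ coming from $\Phi$. Together with $\Hom(\kk^n,W)\subset U_0$, on which the character is trivial, it forms the unipotent radical $\Hom(\kk^N/W,W)$. By cuspidality, the orbit of $B$ contributes zero.

The invertible $B$ form one free orbit. It contributes $\int_{\GL_a(\A)}S(gx)(1)\chi(\det g)|\det g|^zdg$. Integrating one place at a time gives the formula.
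\end{proof}

\subsection{Test vectors above $p$}
Let $v\mid p$, and let $\pi=\Pi_v$ be a quotient of $\Ind_{\overline Q}(\pi_1\otimes\pi_2)$. Sections supported on $\overline QU_0$, tensored with $\cS(V)$, give a map
$$\iota:\cS(\Mat_a)\otimes(\pi_1\otimes\pi_2)\longrightarrow\cR.$$
On the source, $\uu(Y)$ acts by $\phi(X)\mapsto\phi(X+Y)$, and $g\in\GL_a$ sends $\phi\otimes e$ to $|\det g|^{-n/2}\phi(g^{-1}X)\otimes\pi_1(g)e$. Define $\langle e\rangle\in J$ by $[\iota(\phi\otimes e)]=\int\phi(X)\psi(-\tr X)\,dX\cdot\langle e\rangle$, with the self-dual measure.

\begin{lemma}\label{birch}
Let $K_\beta=1+p^\beta\Mat_a(\cO_v)$ with $\beta\geq1$. If $K_\beta$ fixes $e$ and $\chi\circ\det$ is trivial on $K_\beta$, then
$$Z\big(z,\chi,\iota(1_{-K_\beta}\otimes e)\big)=\vol(K_\beta)\,\gamma(1-z-\kappa,\pi_1^\vee\otimes\chi^{-1},\psi)\,\langle e\rangle.$$
\end{lemma}

\begin{proof}
The left side is $\int\widehat{1_{K_\beta}}(g)\langle\pi_1(g)e\rangle\chi(\det g)|\det g|^{z+\kappa+\frac{a-1}2}dg$, where the Fourier transform has kernel $\psi(\tr gX)$. Apply the Godement--Jacquet functional equation for $\GL_a$.
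\end{proof}

\begin{lemma}\label{bruhat}
There is a finite set of characters of $\cO_v^\times$ with the following property. Let $\eta$ be a character of $\kk_v^\times$ such that no $\eta^k$ with $1\le k\le n$ restricts to a member of the set. Then every non-zero $(R,\eta^{-1}\circ\det)$-equivariant functional on $J$ is non-zero on some $\langle e\rangle$.
\end{lemma}

\begin{proof}
Write $\kk_v^N=V_1\oplus V_2$ according to the blocks. For $C\subset V_2$ let $C'$ be its copy in $V_1$, so that $V_1=V_2'\oplus V_0$ with $\dim V_0=a-n$. Let $V_2^0$ be the span of the first $a-1$ basis vectors of $V_2$. Then $R$ consists of the $h$ with $(h-1)V_2\subset V_2^0$.

The induced representation consists of sections over the Grassmannian of $n$-planes $W$. The fibre at $W$ is the representation $\pi_1\otimes\pi_2$ of $\GL(\kk_v^N/W)\times\GL(W)$, and the open cell is given by $W\cap V_1=0$. Suppose that the functional kills the open cell. By the localization principle \cite[\S6]{BZ}, there are then a plane $W=W_1\oplus W_2$, with $W_i\subset V_i$ and $k=\dim W_1>0$, and a non-zero functional on its fibre. The stabilizer of $W$ in $U_0\cdot\Delta R$ acts on this functional through $\psi$, $\eta^{-1}$ and an unramified character. The group $\Hom(V_2/W_2,W_1)$ acts trivially on the fibre, so $W_1\subset W_2'\oplus V_0$.

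\textbf{Case 1:} $W_1\subset(V_2^0)'$. Then $W_1=C'$ with $C\subset W_2\cap V_2^0$. Consider the elements $\Delta h$ with $h-1\in\Hom(V_2,C)$, and the subgroup $\Hom(V_2/C,C')$ of $U_0$. They act trivially on $\kk_v^N/W$. On $W$ they supply the unipotent radical $\Hom(W/(C\oplus C'),C\oplus C')$ and the scalars on $C\oplus C'$.

\textbf{Case 2:} $W_1+(V_2^0)'=V_1$. Then $(W_2\cap V_2^0)'$ maps onto $B=(W_2'\oplus V_0)/W_1$, and $W_2$ has a complement $C\subset V_2^0$. Consider the elements $\Delta h$ with $h-1\in\Hom(V_2/W_2,V_2^0)$, and the subgroup $\Hom(V_2/W_2,W_2'\oplus V_0)$ of $U_0$. They act trivially on $W$. On $\kk_v^N/W=B\oplus C\oplus C'$ they supply the unipotent radical $\Hom(C\oplus C',B)$ and the scalars on $C\oplus C'$.

In both cases $\dim C=k$, and $\psi$ is trivial on the subgroup of $U_0$ that we used. So $\eta^{-k}|_{\cO_v^\times}$ occurs in the action of a central torus on a Jacquet module of $\pi_1$ or $\pi_2$. These modules have finite length, which leaves finitely many possibilities.
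\end{proof}

\section{Cohomological Vectors and Archimedean Period Relations}

In this Section and the next we fix a real place and drop it from the notation. Let $K=\mathrm O(N)$, let $\fp$ be the space of symmetric matrices, and let a superscript $0$ denote an identity component. For a block diagonal subgroup $M$, let $\vol_M$ span the top exterior power of $\fp\cap\mathrm{Lie}(M)$. We write $\vol_k$ when $M=\GL_k$.

\subsection{Finite dimensional representations}
Fix $M\ge-\nu_{a+1}$. For odd $N$, let $\Log=\Log_M$ be the dual of the space of polynomials of degree at most $M$ on $V$. It is spanned by the evaluations $\delta_x$, and $\GL_a\ltimes V$ acts by moving the point $x$. For even $N$ put $\Log=\C$.

Let $\cF=F_\nu^\vee\otimes\Log$, a representation of $\widetilde Q$. Let $\cF^-$ be the subspace on which the centre of $\GL_a$ has the lowest weight, namely $-\sum_{i\le a}\nu_i$. It generates $\cF$ under $U$. As an $H$-module it is the dual of the one with highest weight $(\nu_1,\dots,\nu_a;\nu_{a+1},\dots,\nu_N)$. Let $E_{ik}$ be the standard basis of $\fu=\Mat_a$, and let $D=\det(E_{ik})\in\mathrm U(\fu)$.

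\begin{lemma}\label{branch}
For $-\nu_a\le j\le-\nu_{a+1}$ there are non-zero functionals $\phi_j$ on $\cF$ such that
$$\phi_j(hf)=(\det h_1)^j(\det h_2)^{-j-\w}\phi_j(f)\qquad(h\in H),$$
and such that the restriction of $\phi_j\circ\uu(1)$ to $\cF^-$ is independent of $j$. They are unique up to a common scalar, and
$$\phi_{j+1}\circ D=\prod_{i=1}^a(\nu_i+j+a+1-i)\cdot\phi_j.$$
\end{lemma}

\begin{proof}
A tensor product of non-zero functionals is non-zero on the Cartan component. So existence follows from the following basic cases and powers of $\det$. For $i\le n$, the weight $(1^i,0,\dots,0,(-1)^i)$ admits an $H$-invariant functional, by the Cartan--Helgason theorem. The space $(\wedge^n\C^N)^\vee$ has a functional with character $\det h_2^{-1}$, and for even $N$ also one with character $\det h_1^{-1}$. For odd $N$, the space $\wedge^n\C^N\otimes V$ has one with character $\det h_1$, and $\mathrm{Sym}^jV$ is an $H$-summand of $\Log$.

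The restriction $\beta_j$ of $\phi_j\circ\uu(1)$ to $\cF^-$ transforms under $\Delta\GL_n$ by $\det^{-\w}$. Such a functional is unique up to a scalar, because restriction from $\GL_a$ to $\GL_n$ is multiplicity free. For $f\in\cF^-$ and invertible $X$ we have
$$\phi_j(\uu(X)f)=(\det X)^j\beta_j(X^{-1}f).$$
So $\beta_j$ determines $\phi_j$, and we can make all the $\beta_j$ equal. The function above is a matrix coefficient of $\GL_a$ of highest weight $(\nu_1+j,\dots,\nu_a+j)$. The Capelli operator $\det X\cdot\det(\partial/\partial X)$ acts on matrix coefficients of highest weight $\mu$ by $\prod_i(\mu_i+a-i)$. This gives the last formula.
\end{proof}

\subsection{Construction of the cocycle}
By \cite{VZ,Cl}, the lowest degree of $\mathrm H^*(\fg,K^0\R_+;\pi\otimes F_\nu^\vee)$ is $b$, and all differentials of the complex vanish. For odd $N$ the space $\mathrm H^b$ is a line. For even $N$ it is the sum of two lines, one for each character of $K/K^0$. Let $c$ span one of these lines. If $N$ is even, let $\cc$ be its restriction to $Q$.

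If $N$ is odd we need a second factor. The space $(\GL_a(\R)^0\ltimes V)/\SO(a)$ consists of pairs $(\mathsf v,\mathsf q)$ with $\mathsf q=g\,{}^t\!g$ positive definite. For a row vector $y$, consider the $\Log$-valued form
\begin{equation}\label{thom}
\tau_y=e^{2\pi\ii\,y\mathsf z}\,\delta_{\mathsf z}\,d\mathsf z_1\wedge\dots\wedge d\mathsf z_a,\qquad\mathsf z=\mathsf v+\tfrac{\ii}2\,\mathsf q\,{}^t\!y\in\C^a.
\end{equation}
It is closed, since it is pulled back from a holomorphic form of top degree. It is a Schwartz function of $y$. Its inverse Fourier transform $\tau$ is an equivariant form with values in $\cS(V)\otimes\Log$, that is, a relative Lie algebra cocycle. This is a version of the Mathai--Quillen Thom form; compare \cite{BCG}. We put $\cc=c\wedge\tau$.

In both cases $\cc$ is a cocycle for $(\fh\ltimes\fu,\SO(a)\times\SO(n))$ with values in $\cR\otimes\cF$.

\subsection{A homotopy}
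Fix a sign character $\varepsilon$ and write $Z_j=Z(j,\varepsilon\,\sgn^j,\cdot\,)$. The local $L$-factor has no pole in the range \eqref{crit}, so $Z_j$ is defined there. Let $\fh$ act on $J$ through its second factor. Then $Z_j\otimes\phi_j$ is an $\fh$-map.

If $T$ is an $\fh$-map with target $J$, then $\omega\mapsto T(\omega(\vol_a,\cdot\,))$ maps cochains of $\fh$ to cochains of $\mathfrak{gl}_n$. It commutes with the differentials up to sign, because $\mathfrak{gl}_a$ is unimodular. We thus obtain a cocycle
$$\m_j=(Z_j\otimes\phi_j)\,\cc(\vol_a,\cdot\,)\in C^{a(a-1)/2}(\mathfrak{gl}_n,\SO(n);J).$$

\begin{prop}\label{relation}
The cohomology class of $\m_j\big/\big(\ii^{aj}\prod_{i\le a}\Gamma_\C(\nu_i+j+a+1-i)\big)$ is independent of $j$.
\end{prop}

\begin{proof}
On $M=\cR\otimes\cF$ consider the commuting operators $A_{ik}=E_{ik}\otimes1$ and $B_{ik}=-1\otimes E_{ik}$. The element $E_{ik}$ acts by $A_{ik}-B_{ik}$. We have
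$$\det A-\det B=\sum_{i,k}C_{ik}(A_{ik}-B_{ik}),\qquad C_{ik}=\int_0^1(\partial_{ik}\det)\big(tA+(1-t)B\big)\,dt.$$
The determinant and its differential are semi-invariant under $H$, with the same character. Hence
$$T:\Hom(\fu,M)\to J,\qquad T(f)=(Z_j\otimes\phi_{j+1})\Big(\sum_{i,k}C_{ik}f(E_{ik})\Big),$$
is an $\fh$-map. Define a cochain $\cc'$ of $\fh$ with values in $\Hom(\fu,M)$ by $\cc'(Y_1,\dots)(E)=\cc(E,Y_1,\dots)$. The identity $d\cc(E,Y_1,\dots)=0$ says exactly that
$$(d\cc')(Y_1,\dots)(E)=E\cdot\cc(Y_1,\dots).$$
Apply $T$ and contract with $\vol_a$. We find that $(Z_j\otimes\phi_{j+1})(\det A-\det B)\,\cc(\vol_a,\cdot\,)$ is a coboundary. By \eqref{equiv}, $Z_j\circ D=(2\pi\ii)^aZ_{j+1}$. With Lemma \ref{branch} this gives, in cohomology,
$$(2\pi\ii)^a\,\m_{j+1}=(-1)^a\prod_{i\le a}(\nu_i+j+a+1-i)\cdot\m_j,$$
which is the assertion.
\end{proof}

\section{Non-vanishing of Archimedean Local Integrals}

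Put $j_0=\lceil-\w/2\rceil$. It always satisfies \eqref{crit}.

\begin{thm}\label{nonvan}
Let $\varepsilon$ be a sign character, equal to $\omega_\pi\sgn^a$ if $N$ is odd. One can choose $c$ and a sign character $\eta$ so that
$$\cJ\big(\m_{j_0}(\vol_{a-1})\big)\ne0$$
for every non-zero continuous $(R,\eta\circ\det)$-equivariant functional $\cJ$ on $J$.
\end{thm}

\subsection{Strategy of the proof}
Reorder the basis so that the two blocks occupy the odd and the even positions. For any $m$, let $H_m\subset\GL_m(\R)$ be the subgroup preserving the spans of the odd and of the even basis vectors. Let $P_m$ be the mirabolic subgroup, $N_m$ the upper unipotent subgroup, and $S_m=H_m\cap P_m$. Put
$$G'=\GL_{N-1}(\R),\qquad L=H_{N-1}\subset G'.$$
Then $\vol_L$ has degree $b$. Let $\phi$ be the restriction of $\phi_{j_0}$ to $F_\nu^\vee=F_\nu^\vee\otimes\delta_0$, and define the cohomological vector
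$$u_0=(1\otimes\phi)\,c(\vol_L).$$
It lies in the minimal $K$-type of $\pi$, and $K\cap L$ acts on it by a sign character $\xi$. We extend $\xi$ to a sign character of $H$. Theorem \ref{nonvan} will be deduced from the following statement.

\begin{prop}\label{key}
Let $\lambda$ be a non-zero continuous functional on $\pi$ which transforms by $\xi$ under $K\cap L$. If $\lambda\otimes\phi$ is $S_N^0$-invariant, then $\lambda(u_0)\ne0$.
\end{prop}

Following Sun \cite{Su17}, we would like to construct $\lambda$ by integrating a positive matrix coefficient. This works for the reductive group $L$, but not for $S_N$. We will show that the resulting $L$-period factors through a single tempered representation of $G'$. The Kirillov model of that representation then lets us pass from $L$ to $S_N$.

\subsection{The cohomological vector}

\begin{lemma}\label{vector}
The vector $u_0$ is non-zero.
\end{lemma}

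\begin{proof}
Let $\mathfrak b\supset\fn$ be the Borel subalgebra of a self-dual flag in $\C^N$. By \cite{VZ}, the transpose of $c$ maps each $K^0$-type on which it is non-zero onto the $K^0$-span of $\wedge^b(\fn\cap\fp_\C)\otimes(F_\nu^\vee)^{\fn}$, for one of the $\SO_N(\C)$-classes of such flags. Here $\fp$ is identified with its dual by the trace form. The group $K\cap L$ permutes the classes transitively. So it suffices to find one flag for which $\phi$ is non-zero on $(F_\nu^\vee)^\fn$, and $\fn\cap\fp_\C$ pairs non-degenerately with $\fp_\C\cap\mathrm{Lie}(L)_\C$.

Choose orthogonal bases $e_1,\dots,e_a$ and $f_1,\dots,f_n$ of the two complexified blocks, with $(e_i,e_i)=1$ and $(f_i,f_i)=-1$. In the block containing the last standard vector, arrange that the hyperplane on which $L$ acts is the one where the coordinates sum to zero. Put $g_i=e_i+f_i$, and take the flag given by $g_1,\dots,g_n,e_a,\dots,e_1$. It is self-dual. The involution defining $H$ sends it to an opposite flag, so $\fh_\C+\mathfrak b=\fg_\C$. This gives the first property.

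For the second, view $X\in\fn\cap\fp_\C$ as a symmetric form. Then $X(g_i,g_k)=0$ for all $i,k$, and $X(g_i,e_k)=0$ for $k\ge i$. If $N$ is odd, also $X(e_a,e_a)=0$. Suppose that $X$ vanishes on the two blocks of $L$. Then it vanishes on one block of $H$, and on the other its matrix has the form $(z_i+z_k)$. The relations give $X(e_i,e_i)=X(f_i,f_i)$ for $i\le n$, so all $z_i=0$. Next they give $X(f_i,e_k)=0$ for $k\ge i$, and $X(f_i,e_k)=-X(f_k,e_i)$ for $i,k\leq n$. Hence $X=0$.
\end{proof}

\subsection{Functionals on Kirillov models}
Let $\varrho$ be an irreducible tempered Casselman--Wallach representation of $\GL_m(\R)$, with Whittaker functions $W_u$. Its inner product is $\int_{N_m\backslash P_m}W_u\overline{W_{u'}}$ \cite{JS}. Every function in $C_c^\infty(N_m\backslash P_m,\psi)$ is the restriction of some $W_u$ \cite{Ja10}. We will use the following remark several times.

\begin{itemize}
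\item[$(*)$] Let $u\mapsto D_u$ be a continuous map from a smooth Fr\'echet representation to the distributions on a homogeneous space, equivariant up to a character. Then $D_u$ is a smooth function, and its values are continuous in $u$.
\end{itemize}
This follows from the Dixmier--Malliavin and closed graph theorems. The next lemma is an archimedean form of an argument of Matringe \cite{Mat}.

\begin{lemma}\label{unique}
Let $\xi'$ be a character of $H_m$ with $|\xi'(h)|=|\det h_{\rm odd}/\det h_{\rm even}|^z$ and $z\ge0$. The continuous $(S_m,\xi'^{-1})$-equivariant functionals on $\varrho$ are the multiples of the convergent integral
$$u\mapsto\int_{(N_{m-1}\cap H_{m-1})\backslash H_{m-1}}W_u(h)\,\xi'(h)\,dh.$$
This integral is non-zero on $C_c^\infty(N_m\backslash P_m,\psi)$.
\end{lemma}

\begin{proof}
For $1\le d<m$, let $n_d$ be the number of pairs $i\le d<i'<m$ with $i\equiv i'\bmod 2$. Then $n_d\le d(m-1-d)/2$, so
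$$\epsilon_d:=\tfrac12d(m-d)-n_d+z\cdot(d\bmod2)>0.$$
Whittaker functions satisfy the tempered estimate, and decay rapidly when a simple root is large \cite[Ch.~15]{Wa}. In Iwasawa coordinates, the $d$-th simple root then has exponent $\epsilon_d$ in the integrand. So the integral converges. Its equivariance and the last assertion are clear.

Let $\lambda_0$ be any equivariant functional. We construct functionals $\lambda_k$, depending linearly on $\lambda_0$, which transform by $\psi$ under the last $k$ columns of $N_m$ and by a character $\xi_k^{-1}$ under $S_{m-k}$. Given $\lambda_k$, put $d=m-k-1$, and let $\R^d$ be the unipotent radical of $P_{d+1}$. The function $x\mapsto\lambda_k(xu)$ on $\R^d$ has polynomial growth of degree independent of $u$, and is invariant under $\R^d\cap H_m$. So it is the Fourier transform of a distribution $D_u$ on the space $Y$ of rows supported in the positions congruent to $d$ modulo $2$. The group $H_d$ is transitive on $Y\setminus\{0\}$, with stabilizer $S_d$ at $e_d$. By $(*)$ we may put $\lambda_{k+1}(u)=D_u(e_d)$, and then $\xi_{k+1}=\xi_k|{\det}_Y|^{-1}$.

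Suppose that $\lambda_{k+1}=0$. Then every $D_u$ is supported at $0$, with bounded order. So $\lambda_k$ is killed by a power of the nilradical of the standard parabolic subalgebra of type $(d,m-d)$. It is also an eigenfunctional for $\mathrm{diag}(t1_d,1_{m-d})$, with exponent of real part $\frac12d(m-d)-\epsilon_d$. By Casselman's criterion, such exponents of a tempered representation have real part at least $\frac12d(m-d)$. Hence $\lambda_k=0$. Thus $\lambda_0\mapsto\lambda_{m-1}$ is an injection into the line of Whittaker functionals.
\end{proof}

In the rest of this Subsection let $\w=0$, so that $\pi$ is tempered. Write $N'=N_{N-1}$ and $P'=P_{N-1}$. Let $\Xi$ and $\Xi'$ be the Harish-Chandra functions of $G$ and $G'$. For $f\in C_c^\infty(N'\backslash P',\psi)$ put
$$(u,f)=\int_{N'\backslash P'}W_u\,\overline f.$$
For $\varkappa\in C_c^\infty(G')$ there is a vector $u_{f,\varkappa}\in\pi$, with Kirillov function in $C_c^\infty(N'\backslash G',\psi)$, such that
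\begin{equation}\label{smear}
\langle u,u_{f,\varkappa}\rangle=\int_{G'}\varkappa(g)\,(gu,f)\,dg.
\end{equation}

\begin{lemma}\label{bound}
For each $f$ there is a continuous seminorm $q$ on $\pi$ such that $|(gu,f)|\le q(u)\,\Xi(g)$ for all $g\in G'$.
\end{lemma}

\begin{proof}
Let $\mathcal Z'$ be the centre of $\mathrm U(\fg')$. We use the identity
$$\mathrm U(\fg')=(\fn'-d\psi)\,\mathrm U(\fg')+\mathrm U(\mathrm{Lie}\,P')\,\mathcal Z',$$
which underlies the results of \cite{JS,Ja10}. To check it, give $E_{ik}$ the Kazhdan degree $i-k+1$. Modulo the first summand, the associated graded space is the ring of polynomials on Hessenberg matrices with fixed non-zero superdiagonal. The last row of such a matrix is a polynomial in the other rows and the coefficients of the characteristic polynomial. The identity follows by induction on the degree.

Integrating by parts on $P'$, we obtain for each $X\in\mathrm U(\fg')$ a formula
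\begin{equation}\label{parts}
(Xu,f)=\sum_i(z_iu,f_i),\qquad z_i\in\mathcal Z',\quad\mathrm{supp}\,f_i\subset\mathrm{supp}\,f.
\end{equation}
By \cite{CHH}, $|\langle gu,u'\rangle|\le q_0(u)q_0(u')\,\Xi(g)$ for a continuous seminorm $q_0$. By the closed graph theorem, $q_0$ is bounded by a $C^k$-norm on Kirillov functions with a fixed compact support. So for $\varkappa\in C_c^k(G')$ supported in a fixed neighbourhood of $1$, and any $f'$ supported in $\mathrm{supp}\,f$,
$$\int\varkappa(x)\,(xgu,f')\,dx\ll q_0(u)\,\Xi(g).$$
The Dirac measure at $1$ is a finite sum of right invariant differential operators applied to such functions $\varkappa$. Apply it to $x\mapsto(xgu,f)$ and use \eqref{parts}.
\end{proof}

Finally we record two estimates. Let $\varsigma(g)=1+\log\max(\|g\|,\|g^{-1}\|)$, and let $\rho_M(x)$ be half the sum of $|\alpha(x)|$ over the positive roots of $M$. Since $\rho_G(x,0)=\rho_{G'}(x)+\frac12\sum|x_i|$, we have
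\begin{equation}\label{xi}
\Xi\ll_M\Xi'\varsigma^{-M}\quad\text{on }G',\text{ for all }M.
\end{equation}
Also $2\rho_L\le\rho_{G'}$. Indeed, suppose that $k$ of the odd coordinates of $x$ and $l$ of the even ones lie below a given real number. Among the pairs separated by this number, those of opposite parity outnumber those of equal parity by $(k-l)^2$ or $(k-l)(k-l-1)$. Both are non-negative. Hence $\Xi'\varsigma^{-M}$ is integrable on $L$ for large $M$, and $L^2(G'/L^0)$ is tempered by the criterion of \cite{BK}.

\subsection{Proof of Proposition \ref{key}}
First suppose that $\w$ is even. After a twist we may assume that $\w=0$, so that $\phi$ is $H$-invariant.

\textbf{Step 1: Wigner's lemma.} Let $M$ be $G'$ or $H$. Let $\phi'$ be an $L$-invariant functional on $F_\nu^\vee$ supported on the $M$-isotypic component of one type $E$, and let $u'=(1\otimes\phi')c(\vol_L)$. The two actions of the centre of $\mathrm U(\mathrm{Lie}\,M)$ on $\mathrm{Ext}^*(E^\vee,\pi)$ agree \cite[I.4]{BW}. A coboundary for $L$, paired with $\phi'$ and evaluated on $\vol_L$, lies in $\mathrm{Lie}(L)\pi$. So for $z$ in that centre,
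\begin{equation}\label{wigner}
\big(z-\chi_{E^\vee}(z)\big)u'\in\mathrm{Lie}(L)\,\pi,
\end{equation}
where $\chi_{E^\vee}$ is the infinitesimal character.

Decompose $\phi$ under $G'$. By Lemma \ref{vector}, some component $\phi_1$ gives a non-zero vector $u_1=(1\otimes\phi_1)c(\vol_L)$. Now decompose $\phi_1$ under $H$. The functional $\lambda$ is killed by the parabolic subalgebra $\mathrm{Lie}(S_N)+\R$ of $\fh$, so it has the infinitesimal character of the trivial representation. By \eqref{wigner}, only the $H$-invariant component of $\phi_1$ contributes to $\lambda(u_1)$. That component is a multiple of $\phi$. It therefore suffices to prove that $\lambda(u_1)\ne0$.

\textbf{Step 2: the $L$-period.} The integral
$$B(u,u')=\int_L\langle\ell u,u'\rangle\,\xi(\ell)\,d\ell$$
converges by \eqref{xi}. Sun's positivity theorem (\cite[Theorem 1.5]{Su09}, see also \cite{Su17}) says that $\langle gu,u\rangle>0$ for positive definite $g$ and non-zero $u$ in the minimal $K$-type. Since $K\cap L$ acts on $u_1$ by $\xi$, the Cartan decomposition of $L$ gives $B(u_1,u_1)>0$.

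Put $Tu'(g)=\overline{B(u_1,g^{-1}u')}$ for $g\in G'$. By \eqref{xi}, the convolution on $G'$ of the absolute values of two matrix coefficients of $\pi$ is $O(\Xi'\varsigma^{-M})$ for all $M$. It is thus integrable on $L$. So $T$ is a non-zero continuous $G'$-map from $\pi$ to the tempered representation $L^2(G'/L,\xi)$.

By \eqref{wigner}, the image of $T$ has a real regular infinitesimal character. It also has a central character. Only one irreducible tempered representation $\varrho$ of $G'$ has these characters, because it must be induced from discrete series of $\GL_2(\R)$ and at most one sign character. So the closure of the image is a multiple of $\varrho$. By the multiplicity one theorem \cite{SZ}, $T$ factors through a single map $T_0:\pi\to\varrho$, which we may normalize by the Rankin--Selberg integral
$$\langle T_0u',u''\rangle=\int_{N'\backslash G'}W_{u'}\overline{W_{u''}}\qquad(u''\in\varrho).$$
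Evaluation at the base point gives a non-zero continuous $(L,\xi)$-equivariant functional $\lambda_\varrho$ on $\varrho$ such that
\begin{equation}\label{factor}
\overline{B(u_1,u')}=\lambda_\varrho(T_0u').
\end{equation}

\textbf{Step 3: passing to $S_N$.} Apply Lemma \ref{unique} to $\varrho$. It gives $f\in C_c^\infty(N'\backslash P',\psi)$, viewed as a vector of $\varrho$, with $\lambda_\varrho(f)\ne0$. By Lemma \ref{bound},
$$\lambda'(u)=\int_L(\ell u,f)\,\xi(\ell)\,d\ell$$
is a continuous $(L,\xi)$-equivariant functional on $\pi$. Let $x$ lie in the unipotent radical of $S_N$. For $p\in P'$ and $\ell\in L$ we have $W_u(p\ell x)=\psi(e_{N-1}\ell x)W_u(p\ell)$. The row $e_{N-1}\ell$ and the column $x$ are supported in positions of opposite parity, so the factor is $1$. Hence $\lambda'$ is $S_N$-equivariant. By Lemma \ref{unique} it is a multiple of $\lambda$.

Formula \eqref{smear} holds equally for the Whittaker functions of $\varrho$. It gives $T_0u_{f,\varkappa}=\int\overline{\varkappa(g)}\,g^{-1}f\,dg$. Put $u'=u_{f,\varkappa}$ in \eqref{factor}, and let $\varkappa$ run through an approximate identity. By Lemma \ref{bound} and dominated convergence,
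$$\overline{\lambda'(u_1)}=\lambda_\varrho(f)\ne0.$$
Thus $\lambda(u_1)\ne0$.

\textbf{Step 4: odd $\w$.} Here $N$ is even. Let $\nu^+=\nu+(1^n,0^n)$, and mark the objects attached to $\nu^+$ with a plus sign. Put $E=(\wedge^n\C^N)^\vee$, and let $\phi_E$ be its functional with character $\det h_1^{-1}$. By the translation principle \cite[Ch.~VII]{KV}, $\pi$ is the summand of $\pi^+\otimes E$ with the infinitesimal character of $F_\nu$. Likewise $F_{\nu^+}^\vee$ is the only summand of $E\otimes F_\nu^\vee$ with its infinitesimal character. Hence
$$\mathrm H^b(\pi\otimes F_\nu^\vee)=\mathrm H^b(\pi^+\otimes E\otimes F_\nu^\vee)=\mathrm H^b(\pi^+\otimes F_{\nu^+}^\vee).$$
Let $c^+$ correspond to $c$. The functional $\phi_E\otimes\phi$ restricts to a non-zero multiple of $\phi^+$ on the Cartan component. By Lemma \ref{unique} and the case already treated, there is an equivariant $\lambda^+$ with $\lambda^+(u_0^+)\ne0$. So $(\lambda^+\otimes\phi_E)|_\pi$ is non-zero on $u_0$, and it has the same equivariance as $\lambda$. By Lemma \ref{unique} with $z=\frac12$, it is a multiple of $\lambda$. \qed

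\subsection{Finishing the proof of Theorem \ref{nonvan}}
The functional $\cJ\circ Z_{j_0}$ on $\cR$ is non-zero by Proposition \ref{local}(2).

Let $N$ be even. The two choices of $c$ give the two possible restrictions of $\xi$ to $\mathrm O(a)$. Choose the one for which this restriction is $\varepsilon\,\sgn^{j_0}$. Then choose $\eta$ so that $\lambda=\cJ\circ Z_{j_0}$ also transforms by $\xi$ under $\mathrm O(n-1)$. Since $S_N=\GL_a\cdot\Delta R$, Proposition \ref{key} applies, and $\cJ(\m_{j_0}(\vol_{a-1}))=\pm\lambda(u_0)\ne0$.

Let $N$ be odd. The element $-1\in K$ acts on $c$ by $\omega_\pi(-1)$, and each factor $\mathrm O(n)$ of $K\cap L$ acts on $\vol_L$ by $\det^{a}$. So $\xi$ is $\omega_\pi\sgn^a=\varepsilon$ on both factors. Take $\eta=1$, so that $\cJ\circ Z_0$ transforms by $\xi$ under $H$. Write
$$\cJ Z_0(u\otimes\Phi)=\int D_u(y)\,\widehat\Phi(y)\,dy.$$
By $(*)$, the distribution $D_u$ is smooth away from $0$. The action of the centre shows that it is homogeneous of degree $0$, so it is a bounded function. Thus $\lambda(u)=D_u(e_a)$ is non-zero and satisfies the hypotheses of Proposition \ref{key}.

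The number we want is an integral over $y$ of an $\SO(a)$-invariant function. At $y=te_a$, the form \eqref{thom} restricts on $\fp\cap\fh$ to $t^ae^{-\pi t^2}$ times a fixed volume form of $(\fp\cap\fh)/(\fp\cap\mathrm{Lie}(L))$, once $\phi_0$ is applied. So the number is a non-zero multiple of $\lambda(u_0)\int_0^\infty t^{2a-1}e^{-\pi t^2}dt$, which is not zero. \qed

\section{Modular Symbols and Proofs of the Main Theorems}

We return to the global setting. Fix the sign $\varepsilon$ of a critical pair, and choose $c_v$ and $\eta_v$ for $v\mid\infty$ by Theorem \ref{nonvan}. From now on $c$, $\tau$, $\cF$, $\phi_j$ and $\m_j$ denote products over the real places.

Fix a finite place $\fq\nmid p$ at which $\Pi$ and all the characters $\chi$ under discussion are unramified. Choose a Hecke character $\eta$ of finite order with the given real components, such that $\eta^n$ is ramified at $\fq$. For Theorem \ref{thmB} we also require the hypothesis of Lemma \ref{bruhat} at each $v\mid p$. These conditions can be met by multiplying by even Dirichlet characters of large order, composed with the norm.

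\subsection{Betti classes}
For each of our groups $M$, let $X_M$ be the quotient of $[M]$ by $\R_+$, by the standard connected maximal compact subgroup at infinity, and by a neat level. It is an oriented manifold.

For $u\in\Pi_f$, the form $c\otimes u$ decays rapidly. It therefore defines a class $c(u)\in\mathrm H_c^{rb}(X_G,F_\nu^\vee)$ \cite{Bo}. These classes fill out one eigenspace of $\pi_0(G(\kk_\infty))$ in the $\Pi_f$-isotypic part. So $\sigma\in\mathrm{Aut}(\C)$ carries them to the corresponding classes for ${}^\sigma\Pi$ \cite{Cl,FS}.

For odd $N$ we also need the topological polylogarithm; compare \cite{BKL,BCG}. Let $\mathcal T=X_{\GL_a\ltimes V}$. It is a bundle of tori of dimension $ra$ over $X_{\GL_a}$. Let $\Phi\in\cS(V(\A_f))$ satisfy
\begin{equation}\label{aux}
\Phi_\fq(0)=\widehat\Phi_\fq(0)=0.
\end{equation}
The sum of $\tau\otimes\Phi$ over $V(\kk)$ is a closed $\Log$-valued form on an $\R_+$-bundle over $\mathcal T$. As the $\R_+$-coordinate tends to $\infty$, it decays rapidly, by Poisson summation and \eqref{aux}. As the coordinate tends to $0$, it decays rapidly away from the torsion multisection $\mathcal D$ given by the support of $\Phi$. Integration over $\R_+$ gives a class
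$$\mathrm{Eis}(\Phi)\in\mathrm H^{ra-1}(\mathcal T\setminus\mathcal D,\Log).$$
By \eqref{aux}, the zero section avoids $\mathcal D$, and so do its right translates by elements at $p$.

\begin{lemma}
We have $\sigma(\mathrm{Eis}(\Phi))=\mathrm{Eis}(\sigma\circ\Phi)$.
\end{lemma}

\begin{proof}
The value of $\tau$ at $0\in V$ is a form in $(\mathsf v,\mathsf q)$. By \eqref{thom}, its integral over $\mathsf v$ tends to $\delta_0$ as $\mathsf q\to0$. By Stokes' formula, the residue of $\mathrm{Eis}(\Phi)$ at a point of $\mathcal D$ is therefore the value of $\Phi$ times evaluation at that point, up to a universal sign. So the two classes have the same residues, and their difference comes from $\mathrm H^{ra-1}(\mathcal T,\Log_M)$. This holds compatibly for all $M$.

For $i<ra$, the inverse system $\mathrm H^i(\Z^{ra},\Log_M)$ is essentially zero. Indeed, its terms are finite dimensional and its limit is Koszul cohomology of a power series ring. By the Leray spectral sequence, the system $\mathrm H^{ra-1}(\mathcal T,\Log_M)$ is essentially zero as well. So the difference vanishes.
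\end{proof}

For odd $N$, let $\mathbf e$ project $\cS(V(\kk_\fq))$ onto the subspace where the scalars $\cO_\fq^\times\subset\GL_a$ act by $\eta^{-n}$. Functions in its image satisfy \eqref{aux}. For $x=u\otimes\Phi\in\cR_f$, define a class in $\mathrm H_c^*(X_H,\cF)$ by
$$\cc(x)=c(u)|_{X_H}\quad(N\text{ even}),\qquad\cc(x)=c(u)|_{X_H}\cup\mathrm{Eis}(\mathbf e\Phi)|_{X_H}\quad(N\text{ odd}).$$
The map $X_H\to X_G$ is proper, and $X_H$ maps to $\mathcal T$ through the zero section.

\subsection{The modular symbol}
The functional $\phi_j$ gives a map of local systems on $X_H$,
$$\widetilde\phi_j=\mathbf n(\det h_1)^j\,\mathbf n(\det h_2)^{-j-\w}\,\phi_j:\cF\to\C.$$
If $N$ is even, let $\yy\in\mathrm H^{rn-1}(X_{\GL_n},\C)$. If $N$ is odd, let $\yy=\eta\circ\det$, in degree $0$. We pull $\yy$ back by the second projection. For a locally constant function $f$ on $\kk^\times\backslash\A^\times$ and a small enough level $K_H$, put
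$$\cM_j(x,f)=\vol(K_H)\int_{X_H}f(\det h_1/\det h_2)\;\widetilde\phi_j(\cc(x))\cup\yy.$$
This does not depend on $K_H$.

\begin{prop}\label{symbol}
\begin{enumerate}
\item Given $\zeta=\otimes_{v\nmid\infty}\zeta_v$ and $\yy$, there is a constant $C$ with the following property. Let $(\chi,j)$ be critical of sign $\varepsilon$, and let $x\in\cR_f$ and $A$ be as in Proposition \ref{global}, with $A$ entire. Then
$$\cM_j(x,\chi)=C\,e_\infty(j)\,A(j).$$
\item One can choose $\zeta$ and $\yy$ so that $C\ne0$. If $\Pi$ is nearly ordinary, one can do so with $\zeta_v=\langle e_v\rangle$ for all $v\mid p$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Represent $\yy$ by a form of moderate growth \cite{Bo}, and integrate first over the block $\GL_a$. Up to a fixed constant, this gives the form on the second block obtained by applying $\Theta(j,\chi,\cdot\otimes x)$ to $\phi_j\,\cc(\vol_a,\cdot\,)$. For odd $N$ we have undone the integration over $\R_+$. We may also omit $\mathbf e$ there, because the integral against $\eta$ transforms by $\eta^{-n}$ under the central subgroup $\cO_\fq^\times$ of $H$.

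By Proposition \ref{global}, the form is $A(j)\,S(\m_j\otimes\zeta)$. By Proposition \ref{relation}, $S(\m_j\otimes\zeta)/e_\infty(j)$ is independent of $j$ up to the differential of a Schwartz form. So (1) holds, with $C$ a fixed non-zero multiple of
$$\int S(\m_{j_0}\otimes\zeta)\wedge\yy.$$

(2) We first find a continuous functional $\cE$ on $\cS_n$ with $\cE\circ S\ne0$, which is $(R(\kk_v),\eta_v^{-1})$-equivariant for all $v\mid p\infty$.

For odd $N$ take $\cE(f)=\int_{[\GL_n]}f\cdot\eta\circ\det$. For even $N$, let $\cE(f,\Phi')$ be the integral of $f$ against the value at $s_2=1$ of the Eisenstein series
$$\eta(\det h)|\det h|^{s_2}\int_{\kk^\times\backslash\A^\times}\sum_{y\in\kk^n\setminus0}\Phi'(tyh)\,(\eta^n\omega_{\Pi^u})(t)\,|t|^{ns_2}\,d^\times t.$$
This series is entire, since $\eta^n\omega_{\Pi^u}$ is ramified at $\fq$.

In both cases, the composite with $\Theta(z,\chi,\cdot\,)$ is the Bump--Friedberg integral at $s_2=1$, where $\Phi'=\widehat\Phi$ if $N$ is odd. For a large finite set $\Sigma$ of places, that integral equals \cite{BF,Mat}
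$$L^\Sigma(z+\kappa,\Pi\otimes\chi)\;L^\Sigma(s_2,\Pi^u,\wedge^2\otimes\eta)\;\prod_{v\in\Sigma}\mathcal B_v .$$
Here $\mathcal B_v$ is the integral of $W_v(h)\Phi'_v(e_Nh)$ against a character over $(N_N\cap H)\backslash H$, in the ordering of Section 4. At real places it converges for $\mathrm{Re}\,s_2\ge1$ and large $\mathrm{Re}\,z$, by the estimate in Lemma \ref{unique}. Choose the Kirillov function of $W_v$ supported near $1$, and then $\Phi'_v$ supported near $e_N$. Then $\mathcal B_v\ne0$. By Shahidi's theorem \cite{Sh}, $L^\Sigma(s_2,\Pi^u,\wedge^2\otimes\eta)$ does not vanish at $s_2=1$. So the integral is non-zero for a suitable $z$ with large real part. By Propositions \ref{local} and \ref{global}, $\Theta$ takes values in the image of $S$. This settles the odd case.

In the even case, fix $\Phi'$ outside $p\infty$ and regard $\cE(f,\cdot\,)$ as a distribution on $\prod_{v\mid p\infty}(\kk_v^n\setminus0)$. It is a smooth function, by $(*)$ and its obvious analogue at $p$. Its value at $e_n$ is the required $\cE(f)$.

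Now start with a pure tensor on which $\cE\circ S$ is non-zero, and change it one place at a time. By Lemma \ref{bruhat} we may replace its component at $v\mid p$ by some $\langle e_v\rangle$. By Theorem \ref{nonvan} we may replace its component at $v\mid\infty$ by $\m_{j_0}(\vol_{a-1})$. We obtain $\zeta$ such that
\begin{equation}\label{test}
\cE\big(S(\m_{j_0}\otimes\zeta)(\vol_{a-1})\big)\ne0.
\end{equation}
For odd $N$ this says that $C\ne0$. For even $N$, the functional $\cE$ is invariant under $\mathfrak{gl}_{n-1}(\kk_\infty)$, so the expression in \eqref{test} vanishes on coboundaries with values in $\cS_n$. The complex with values in $\cS_n$ computes cohomology with compact supports \cite{Bo}. So $S(\m_{j_0}\otimes\zeta)$ is non-zero in $\mathrm H_c^*(X_{\GL_n},\C)$, and Poincar\'e duality provides $\yy$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Put $\mathcal L(\Pi,\chi,j)=e_\infty(j)L(\kappa+j,\Pi\otimes\chi)/\mathcal G(\chi)^a$. Fix $\sigma$ and a finite set of critical pairs of sign $\varepsilon$. Choose $\fq$, $\eta$, $\zeta$ and $\yy$ with $C\ne0$. For each $\chi$, Proposition \ref{local} gives $x=\otimes x_v$ such that
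\begin{equation}\label{tv}
Z(z,\chi_v,x_v)=L(z+\kappa,\Pi_v\otimes\chi_v)\,\zeta_v
\end{equation}
at all finite places. Then $\cM_j(x,\chi)=C\,\mathcal G(\chi)^a\mathcal L(\Pi,\chi,j)$.

The modular symbol is defined topologically. So $\sigma(\cM_j(x,\chi))$ is the modular symbol of $(\sigma x,{}^\sigma\chi)$ for ${}^\sigma\Pi$, formed with the conjugates of $\eta$, $\yy$ and the $\phi_j$. The conjugates of the $\phi_j$ are again normalized as in Lemma \ref{branch}.

Apply $\sigma$ to the coefficients of the Laurent series \eqref{tv}. The $L$-factor becomes that of ${}^\sigma\Pi_v\otimes{}^\sigma\chi_v$ \cite[Lemme 4.6]{Cl}, and $\psi(X)$ becomes $\psi(t_\sigma X)$. Translation by the scalar matrix $t_\sigma\in\GL_a$ restores $\psi$. We get
$$Z(z,{}^\sigma\chi_v,\sigma x_v)={}^\sigma\chi_v(t_\sigma)^a\,L(z+\kappa,{}^\sigma\Pi_v\otimes{}^\sigma\chi_v)\,\zeta'_v,$$
where $\zeta'_v=t_\sigma\cdot\sigma\zeta_v$ does not depend on $\chi$. Proposition \ref{symbol}(1), applied to ${}^\sigma\Pi$, now gives a constant $C_\sigma$ such that
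\begin{equation}\label{prop}
\sigma\big(\mathcal L(\Pi,\chi,j)\big)=C_\sigma\,\mathcal L({}^\sigma\Pi,{}^\sigma\chi,j)
\end{equation}
for all pairs in our finite set. The same argument applies to ${}^\sigma\Pi$ and $\sigma^{-1}$. So either all values of sign $\varepsilon$ vanish for all conjugates, and there is nothing to prove, or \eqref{prop} holds for all pairs of sign $\varepsilon$ with a unique $C_\sigma\ne0$.

In the second case fix a pair with $\mathcal L_1=\mathcal L(\Pi,\chi_1,j_1)\ne0$. By \eqref{prop}, the map $\sigma\mapsto\mathcal L(\Pi,{}^\sigma\chi_1,j_1)/\mathcal L_1$ is a cocycle of $\mathrm{Gal}(\Q(\Pi,\chi_1)/\Q(\Pi))$ with values in $\Q(\Pi,\chi_1)^\times$. By Hilbert's Theorem 90 it has the form $\sigma(d)/d$. Put $\Omega^\varepsilon(\Pi)=\mathcal L_1/d$. Then the formula of the theorem holds for all $\sigma$ fixing $\Q(\Pi)$. Hence $\Omega^\varepsilon({}^\sigma\Pi)=\sigma(\Omega^\varepsilon(\Pi))/C_\sigma$ depends only on ${}^\sigma\Pi$, and the formula holds for all $\sigma$. \qed

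\subsection{Proof of Theorem \ref{thmB}}
The congruences are obtained as in \cite{AG,DJR,LW}. It is enough to treat one sign $\varepsilon$, since we may then project each measure to its $\varepsilon$-part and add. Choose $\zeta$ and $\yy$ by Proposition \ref{symbol}(2).

At finite $v\nmid p$, choose $x_v$ satisfying \eqref{tv} for $\chi_v=1$, and hence for all unramified $\chi_v$. Let $x^p$ be their product. Put $e=\otimes_{v\mid p}e_v$, $\cO_p=\cO_\kk\otimes\Z_p$ and $K_\beta=1+p^\beta\Mat_a(\cO_p)$. For large $\beta$ define
$$x_\beta=x^p\otimes\iota(1_{-K_\beta}\otimes e),\qquad\mu_j(\mathfrak a)=\vol(K_\beta)^{-1}\cM_j(x_\beta,1_{\mathfrak a})\quad(\mathfrak a\in\mathrm{Cl}_\beta).$$

\textbf{Interpolation.} We have $x_\beta=\sum_{g\in K_\beta/K_{\beta+1}}g\,x_{\beta+1}$, and $\cM_j(\cdot\,,1_{\mathfrak a})$ is $K_\beta$-invariant. So $\mu_j$ is a distribution on $\mathrm{Cl}_\infty$. The function $L^{[p]}$ is entire, by Lemma \ref{birch} and Proposition \ref{local}(1). By Lemma \ref{birch} and Proposition \ref{symbol},
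\begin{equation}\label{interp}
\int\chi\,d\mu_j=C\,e_\infty(j)\,L^{[p]}(\kappa+j,\Pi\otimes\chi)\qquad\text{if }\chi_\infty\sgn^j=\varepsilon.
\end{equation}

\textbf{Boundedness.} Put $x_0=x^p\otimes\iota(1_{\Mat_a(\cO_p)}\otimes e)$, $t=(p1_a,1_n)$ and $\gamma_\beta=\uu(1)t^\beta$, with components above $p$ only. Then
$$x_\beta=\alpha^{-\beta}\gamma_\beta x_0.$$
Fix a small level $K^p$ for $H$ outside $p$, and a small open subgroup $K'\subset\GL_n(\cO_p)$. Let $K_{H,\beta}=K^p\cdot K_\beta\cdot\Delta K'$. Its volume is a fixed multiple of $\vol(K_\beta)$. All the groups $\gamma_\beta^{-1}K_{H,\beta}\gamma_\beta$ lie in one compact open subgroup, which fixes the tensor factors of $x_0$.

The vector $x_0$ involves finitely many classes $c(u)$ and $\mathrm{Eis}(\mathbf e\Phi)$. They live on fixed spaces whose integral cohomology is finitely generated, and so does $\yy$. After scaling, all these classes are integral over the ring of integers $\cO$ of a finite extension of $\Q_p$. Here we use lattices in $F_\nu^\vee$ and $\Log$ which are stable under the integral points at $p$ and are sums of eigenspaces of $t$. Let $\Lambda\subset\cF$ be their tensor product. We may also assume that all $\phi_j$ are integral on $\Lambda$.

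Translate by $\gamma_\beta$ and restrict to $X_H$. At level $K_{H,\beta}$, the class $\cc(x_\beta)$ then comes from the local system of sections $\mathsf s$ with $h_p^{-1}\mathsf s\in\Lambda_\beta:=\alpha^{-\beta}\gamma_\beta\Lambda$. By \eqref{ord}, $\alpha^{-1}t$ acts by a unit on $\cF^-$, and by multiples of $p$ on the other eigenspaces. Therefore
\begin{equation}\label{lattice}
\Lambda_\beta\subset\uu(1)(\Lambda\cap\cF^-)+p^\beta\Lambda\subset\Lambda.
\end{equation}
Moreover
$$\widetilde\phi_j(\mathsf s)=\cN(\det h_1/\det h_2)^j\,\cN(\det h_2)^{-\w}\,\phi_j(h_p^{-1}\mathsf s).$$
So $\widetilde\phi_j$ is integral on this local system. After one more scaling, independent of $\beta$ and $j$, every $\mu_j$ takes values in $\cO$.

\textbf{Congruences.} By Lemma \ref{branch} and \eqref{lattice}, $\phi_j\equiv\phi_{j_0}$ modulo $p^\beta$ on $\Lambda_\beta$. On the components of $X_H$ above $\mathfrak a\in\mathrm{Cl}_\beta$, the function $\cN(\det h_1/\det h_2)$ is constant modulo $p^\beta$. Hence
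$$\mu_j(\mathfrak a)\equiv\cN(\mathfrak a)^{j-j_0}\mu_{j_0}(\mathfrak a)\pmod{p^\beta}.$$
Letting $\beta$ grow gives $\mu_j=\cN^{j-j_0}\mu_{j_0}$. The scalings have only changed the non-zero constant $C$. By \eqref{interp}, the measure
$$\mu=\big(C\,\Omega^\varepsilon(\Pi)\big)^{-1}\cN^{-j_0}\mu_{j_0}$$
has the required values at all critical pairs of sign $\varepsilon$. \qed

\begin{thebibliography}{JLST}\small
\bibitem[AGJ]{AGJ} A. Aizenbud, D. Gourevitch, H. Jacquet, \emph{Uniqueness of Shalika functionals: the Archimedean case}, Pacific J. Math. 243 (2009).
\bibitem[AG]{AG} A. Ash, D. Ginzburg, \emph{$p$-adic $L$-functions for $\GL(2n)$}, Invent. Math. 116 (1994).
\bibitem[BKL]{BKL} A. Beilinson, G. Kings, A. Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. 371 (2018).
\bibitem[BK]{BK} Y. Benoist, T. Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. 17 (2015).
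\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$}, Jpn. J. Math. 15 (2020).
\bibitem[BZ]{BZ} I. Bernstein, A. Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[Bl]{Bl} D. Blasius, \emph{Period relations and critical values of $L$-functions}, Pacific J. Math. 181 (1997).
\bibitem[Bo]{Bo} A. Borel, \emph{Regularization theorems in Lie algebra cohomology. Applications}, Duke Math. J. 50 (1983).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BF]{BF} D. Bump, S. Friedberg, \emph{The exterior square automorphic $L$-functions on $\GL(n)$}, Israel Math. Conf. Proc. 3 (1990).
\bibitem[CJLT]{CJLT} C. Chen, D. Jiang, B. Lin, F. Tian, \emph{Archimedean non-vanishing, cohomological test vectors, and standard $L$-functions of $\GL_{2n}$: real case}, Math. Z. 296 (2020).
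\bibitem[Ch]{Ch} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.
\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[CK]{CK} L. Clozel, A. Kret, \emph{On the central value of Rankin $L$-functions for self-dual algebraic representations of linear groups over totally real fields}, arXiv:2306.05049.
\bibitem[CPR]{CPR} J. Coates, B. Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\Q$}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[De]{De} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem[DJR]{DJR} M. Dimitrov, F. Januszewski, A. Raghuram, \emph{$L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. 156 (2020).
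\bibitem[FS]{FS} J. Franke, J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
\bibitem[FJ]{FJ} S. Friedberg, H. Jacquet, \emph{Linear periods}, J. Reine Angew. Math. 443 (1993).
\bibitem[Ge]{Ge} L. Gehrmann, \emph{On Shalika models and $p$-adic $L$-functions}, Israel J. Math. 226 (2018).
\bibitem[GJ]{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
\bibitem[GR]{GR} H. Grobner, A. Raghuram, \emph{On the arithmetic of Shalika models and the critical values of $L$-functions for $\GL_{2n}$}, Amer. J. Math. 136 (2014).
\bibitem[HR]{HR} G. Harder, A. Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}, Ann. of Math. Stud. 203, 2020.
\bibitem[Ja79]{Ja79} H. Jacquet, \emph{Principal $L$-functions of the linear group}, Proc. Sympos. Pure Math. 33, Part 2 (1979).
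\bibitem[Ja10]{Ja10} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem[JLST]{JLST} D. Jiang, D. Liu, B. Sun, F. Tian, \emph{On the Blasius--Deligne conjecture for the standard $L$-functions of symplectic type}, arXiv:2509.00434.
\bibitem[JST]{JST} D. Jiang, B. Sun, F. Tian, \emph{Period relations for standard $L$-functions of symplectic type}, preprint, 2019.
\bibitem[KV]{KV} A. Knapp, D. Vogan, \emph{Cohomological induction and unitary representations}, Princeton, 1995.
\bibitem[LBF]{LBF} \emph{On local Bump--Friedberg integrals}, preprint, arXiv:2612.07014.
\bibitem[LT]{LT} B. Lin, F. Tian, \emph{Archimedean non-vanishing, cohomological test vectors, and standard $L$-functions of $\GL_{2n}$: complex case}, Adv. Math. 369 (2020).
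\bibitem[LW]{LW} D. Loeffler, C. Williams, \emph{$P$-adic $L$-functions for $\GL(3)$}, arXiv:2111.04535.
\bibitem[Mah]{Mah} J. Mahnkopf, \emph{Cohomology of arithmetic groups, parabolic subgroups and the special values of $L$-functions on $\GL_n$}, J. Inst. Math. Jussieu 4 (2005).
\bibitem[Mat]{Mat} N. Matringe, \emph{On the local Bump--Friedberg $L$-function}, J. Reine Angew. Math. 709 (2015); \emph{A specialisation of the Bump--Friedberg $L$-function}, Canad. Math. Bull. 58 (2015).
\bibitem[Pa]{Pa} A. Panchishkin, \emph{Motives over totally real fields and $p$-adic $L$-functions}, Ann. Inst. Fourier 44 (1994).
\bibitem[PSR]{PSR} I. Piatetski-Shapiro, S. Rallis, \emph{A new way to get Euler products}, J. Reine Angew. Math. 392 (1988).
\bibitem[RS]{RS} A. Rai, G. Sachdeva, \emph{Algebraicity of ratios of special $L$-values for $\GL(n)$}, arXiv:2403.15795.
\bibitem[Sh]{Sh} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997).
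\bibitem[Su09]{Su09} B. Sun, \emph{Positivity of matrix coefficients of representations with real infinitesimal characters}, Israel J. Math. 170 (2009).
\bibitem[Su17]{Su17} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).
\bibitem[Su19]{Su19} B. Sun, \emph{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. 168 (2019).
\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).
\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984).
\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\end{thebibliography}
\end{document}
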